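# CR manifolds all of whose chains are closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the strictly pseudoconvex CR manifolds, of any dimension, all of whose chains are closed. They are the finite quotients of the standard sphere and the quotients of the Heisenberg group by groups containing a vertical translation. No compactness, embeddability, symmetry or bound on the periods is assumed. In particular, the ball is the only bounded strictly pseudoconvex domain whose boundary chains are all closed.

## 1. Introduction

Let $(M,H,J)$ be a $C^\infty$ strictly pseudoconvex integrable CR manifold of dimension $2n+1\ge3$. Each line transverse to the contact distribution $H$ is tangent to a unique *chain*. Chains are the CR analogue of geodesics [CM]. On the sphere $S=S^{2n+1}$ they are the circles cut out by complex lines. Riemannian geometry has an infinite-dimensional family of Zoll metrics, all of whose geodesics are closed. We solve the corresponding CR problem: **for which $M$ are all chains closed?**

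### Previous results

The best results I know of concern dimension three.

* Castro and Montgomery [CaM] found non-closed chains for the nonstandard left-invariant CR structures on $SU(2)$, leaving open a possible finite set of exceptions.
* Maeda [Ma] removed the exceptions and solved the problem for left-invariant structures on three-dimensional Lie groups. Only spherical structures on $SU(2)$, $SO(3)$ and the Heisenberg group modulo $\mathbb Z$ occur.
* Without symmetry, Bertrand, Della Sala and Lamel [BDL] proved that a strictly pseudoconvex $C^{12}$ hypersurface in $\mathbb C^2$ is spherical if its chains are boundaries of stationary discs. This hypothesis requires much more than closedness.

Here *spherical* means locally CR equivalent to $S$.

### New results

Let $\mathbb H=\{\operatorname{Im}w=|z|^2\}\subset\mathbb C^n\times\mathbb C$ be the Heisenberg group, with coordinates $z$ and $u=\operatorname{Re}w$. A *vertical translation* is a map $(z,u)\mapsto(z,u+u_0)$ with $u_0\ne0$.

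**Theorem 1.** *Let $M$ be connected. All chains of $M$ are closed if and only if $M$ is CR equivalent to one of the following:*

1. *$S/\Gamma$, where $\Gamma\subset U(n+1)$ is finite and acts freely;*
2. *$\mathbb H/\Gamma$, where $\Gamma\subset\mathbb H\rtimes U(n)$ is discrete, acts freely, and contains a vertical translation.*

*In particular, the standard sphere is the only simply connected example.*

The main step is local.

**Theorem 2.** *Let $p\in M$, and let $\mathcal V\subset\mathbb PTM$ be an open set containing some line of $H_p$. If every chain tangent to a line in $\mathcal V$ is closed, then $M$ is spherical near $p$.*

The chains in Theorem 2 are allowed to travel arbitrarily far before closing. A chain that bounds a disc is closed, so we obtain at once:

**Corollary 3.** *A smooth strictly pseudoconvex hypersurface in $\mathbb C^{n+1}$ whose chains are boundary curves of holomorphic discs is spherical.*

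For smooth hypersurfaces, this extends [BDL] to all dimensions and removes stationarity.

**Corollary 4.** *If all chains on the boundary of a smoothly bounded strictly pseudoconvex domain $D\Subset\mathbb C^{n+1}$ are closed, then $D$ is biholomorphic to the ball.*

### Method

We start from the approach of Bor and Willse [BW]. They fix a contact form and express the Fefferman metric through one connection form and one curvature function. This gives explicit chain equations, from which they characterize projective path geometries. We apply the CR form of this description to chains that are almost tangent to $H$.

There are two difficulties. First, closed chains need not have locally bounded periods. Section 3 deals with this using conjugate points. Second, in dimension three the Cartan curvature is invisible to first-order perturbation theory. Section 4 detects it at second order.

## 2. Chains

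### 2.1. The Fefferman metric and the action

Fix a positive contact form $\theta$. Let $|\xi|^2=d\theta(\xi,J\xi)$ on $H$, extended to $TM$ with the Reeb field in its kernel. Let $\omega_j{}^k$ be the Tanaka–Webster connection forms in a local unitary frame. Put $\alpha=i\omega_j{}^j$, and let $R$ be the Webster scalar curvature.

The Fefferman metric [F, L] is the following Lorentz metric on a circle bundle over $M$ with fibre coordinate $\chi$:
$$
g=|\cdot|^2+\frac4{n+2}\,\theta\cdot\Big(d\chi+\alpha-\frac{R\,\theta}{2(n+1)}\Big).
$$
For $n=1$ this is the formula in [BW, §2]. Chains are the projections of the non-vertical null geodesics. By [CMMM, Theorem 1.1], they are also the extremals of
$$
\mathcal A(\gamma)=\int\Big(\frac{|\dot\gamma|^2}{\theta(\dot\gamma)}+\frac4{n+2}\alpha(\dot\gamma)-V\theta(\dot\gamma)\Big),
\qquad V=\frac{2R}{(n+1)(n+2)}, \tag{1}
$$
among curves with $\theta(\dot\gamma)>0$. On loops in a contractible chart, $\mathcal A$ is independent of the frame and of the parametrization. It is unchanged when $\theta$ is multiplied by a positive constant.

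Parametrize chains by $\theta(\dot\gamma)=1$. This defines a local flow $\varphi_t$, without fixed points, on $N=\mathbb PTM\setminus\mathbb PH$. A chain is *closed* if the corresponding orbit is periodic.

### 2.2. Conjugate points

Since $\partial_\chi$ is a Killing field, $t$ is an affine parameter on a null geodesic $\hat\gamma$ over $\gamma$. Since $g(\partial_\chi,\hat\gamma')\neq0$, projection identifies the Euclidean space $\hat\gamma'^\perp/\hat\gamma'$ with $TM/\dot\gamma$. The linearized flow along the orbit of $x\in N$, modulo the flow direction, is therefore the Jacobi equation
$$
Y''+\mathcal R_x(t)Y=0,\qquad Y(t)\in\mathbb R^{2n},
$$
with $\mathcal R_x$ symmetric. Here $Y$ is the displacement of the chain modulo its tangent. Linearized return maps preserve the Wronskian, so they have determinant one.

A time $t>0$ is *conjugate*, of multiplicity $m\geq 1$, if the solutions with $Y(0)=Y(t)=0$ form an $m$-dimensional space. List the conjugate times with multiplicity as $t_1(x)\le t_2(x)\le\cdots$, with the value $\infty$ when they run out.

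As in the Morse index theorem, $t_k(x)$ is the zero of the $k$-th Dirichlet eigenvalue $\mu_k(x,t)$ of $-d^2/dt^2-\mathcal R_x$ on $[0,t]$. This eigenvalue is continuous in $(x,t)$ and strictly decreasing in $t$. We need three consequences.

**(C1)** The set $\{t_k<\infty\}$ is open and $t_k$ is continuous on it. This remains true when the structure depends smoothly on a parameter.

**(C2)** If $x$ is periodic and $t_1(x)<\infty$, then every $t_k$ is finite at every point of its orbit. Indeed, periodicity gives arbitrarily many disjoint intervals on which the index form takes negative values.

**(C3)** Suppose $\sigma>0$ is smooth and $\varphi_{\sigma(y)}(y)=y$ for all $y$ near $x$. Then the number $k$ of conjugate times in $(0,\sigma(y)]$ is locally constant, and $\sigma=t_k$.

To see (C3), note that all nearby chains from one base point return to that point. So $\sigma(y)$ is conjugate with the maximal multiplicity $2n$. Thus exactly $2n$ of the continuous functions $\mu_j(y,\sigma(y))$ vanish at each $y$, and the number of negative ones is locally constant.

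On $S$, the chains through a point become the vertical lines of $\mathbb H$ when that point is sent to infinity. Hence the conjugate times on $S$ are exactly the times of complete circuits, each with multiplicity $2n$.

## 3. A common period

A *period function* on an open subset of $N$ is a continuous function $\sigma>0$ with $\varphi_{\sigma(x)}(x)=x$.

**Proposition 5.** *Let $U\subset N$ be open, connected and invariant. Suppose that all orbits in $U$ are periodic and that $t_1<\infty$ on $U$. Then, for some $k$, the function $t_k$ is a period function on all of $U$, and every period function on an open subset of $U$ is at least $t_k$.*

The hypothesis on $t_1$ is needed: on $\mathbb H/\mathbb Z$, the periods are unbounded near the vertical chains. The proof adapts the Baire category argument of Epstein [E] and Edwards–Millett–Sullivan [EMS]. Conjugate times supply the period bound that this argument requires.

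**Lemma 6.** *Let $P$ be a $C^1$ map with $\|dP-I\|\le\delta$ on a convex set containing $y,Py,\dots,P^jy$. If $P^jy=y$ and $(1+\delta)^j\le 3/2$, then $Py=y$.*

*Proof.* Put $v_i=P^{i+1}y-P^iy$. Then $|v_{i+1}-v_i|\le\delta|v_i|$, so $|v_i-v_0|\le|v_0|/2$ for $i<j$. Since $\sum_{i<j}v_i=0$, we get $v_0=0$. ∎

*Proof of Proposition 5.* Let $\tau(x)$ be the least period of $x$. The function $\tau$ is lower semicontinuous. Let $P$ be the germ at $x$ of the first return map to a small transversal. A period function near $x$ with value $j\tau(x)$ at $x$ exists exactly when $P^j=\mathrm{id}$. It is then the $j$-th return time, extended to be constant along orbits, so it is smooth.

Let $\mathcal G\subset U$ be the open set of points where $P$ has finite order $m(x)$. Put $\sigma_0=m\tau$ on $\mathcal G$. Every period function is at least $\sigma_0$.

A germ of finite order is linear in suitable coordinates, by Bochner's theorem. A power of a linear map is the identity near one point only if it is the identity everywhere. Hence near $x\in\mathcal G$ the function $\sigma_0$ is the $m(x)$-th return time, and so it is smooth. By (C3), $\sigma_0=t_k$ with $k$ locally constant on $\mathcal G$. It remains to show that $\mathcal B=U\setminus\mathcal G$ is empty.

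Suppose not. By Baire's theorem, $\tau|_{\mathcal B}$ has a point of continuity $x_0$. Take a small open transversal disc $\Sigma$ about $x_0$ on which the first return map $P$, with values in a larger disc, and the return time $T$ are smooth. If $\Sigma$ is small enough, continuity gives $\tau=T$ on $\mathcal B\cap\Sigma$. Thus $P$ fixes $\mathcal B\cap\Sigma$ pointwise.

Let $C$ be a component of $\Sigma\setminus\mathcal B$. We claim that $P=\mathrm{id}$ on $C$.

Choose $x\in\partial C\cap\Sigma\subset\mathcal B$. On $C$ we have $\sigma_0=t_k$ for a single $k$. By (C1) and (C2), $\sigma_0(y)\to t_k(x)<\infty$ as $y\to x$ in $C$. So $t_k(x)=j\tau(x)$ for some integer $j$, and
$$
P^jy=y\quad\text{for all }y\in C\text{ near }x. \tag{2}
$$
In particular $(dP_x)^j=I$.

Suppose $dP_x\ne I$. Since $dP_x$ has finite order and determinant one, $dP_x-I$ has rank at least two. Near $x$, the fixed points of $P$, and hence the points of $\mathcal B\cap\Sigma$, then lie in a submanifold of codimension two. Its complement in a small ball about $x$ is connected and meets $C$, so it lies in $C$. By (2) and density, $P^j=\mathrm{id}$ near $x$. This contradicts $x\in\mathcal B$.

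Therefore $dP_x=I$. By (2) and Lemma 6, $P=\mathrm{id}$ on a nonempty open subset of $C$, and there $T=\sigma_0$. The subset $\{T=\sigma_0\}$ of $C$ is closed. It is also open, because both functions are continuous times of arrival at the transversal, and such times are locally unique. So it equals $C$, which proves the claim.

It follows that $P=\mathrm{id}$ on all of $\Sigma$, contradicting $x_0\in\mathcal B$. ∎

## 4. Perturbing the action on the Heisenberg group

For a real polynomial $F(z,\bar z,u)$, consider the hypersurface $\operatorname{Im}w=|z|^2+F$, with coordinates $(z,u)$ and contact form
$$
\theta_F=\tfrac i2\,\partial(\operatorname{Im}w-|z|^2-F).
$$
Let $\mathcal A^F$ be its action (1). We use it only on compact sets where $F$ is small.

For $F=0$ we have $\theta_0=\frac14du+\frac12\operatorname{Im}(\bar z\cdot dz)$, with Levi form $|dz|^2$. The non-vertical chains of $\mathbb H$, traversed once, form a connected real-analytic manifold $\mathcal C$. Each projects to a circle in a complex affine line of $\mathbb C^n$. If this circle has radius $r$, then $\theta_0(\dot\gamma)=r|\dot z|/2$.

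Put $\delta_\rho(z,u)=(\rho z,\rho^2u)$. We say that $F$ has *weight* $k$ if $F\circ\delta_\rho=\rho^kF$. Define
$$
L_F=\frac d{dt}\Big|_{t=0}\mathcal A^{tF}.
$$
This functional is linear in $F$, and its restriction to $\mathcal C$ is real-analytic. We have
$$
\mathcal A^F(\delta_\rho\gamma)=\mathcal A^{\rho^{-2}F\circ\delta_\rho}(\gamma). \tag{3}
$$
So if $F$ has weight $k$, then $L_F$ is homogeneous of degree $k-2$ under dilations.

### 4.1. Reduction when $F$ is independent of $u$

Put $\Phi=|z|^2+F$. The Levi form is the Kähler metric $h=(\Phi_{j\bar k})$, and $d\theta_F$ is its Kähler form. The Tanaka–Webster connection is the lift of the Levi-Civita connection of $h$, so
$$
d\alpha=-i\partial\bar\partial\log\det h,\qquad R=-2h^{j\bar k}(\log\det h)_{j\bar k}.
$$
Let $\gamma=(z,u)$ be a loop whose projection $z$ bounds a disc $\mathbb D$. For any constant $\lambda>V$, completing the square in (1) gives
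$$
\mathcal A^F(\gamma)=W_\lambda(z)+\oint E^2, \tag{4}
$$
where
$$
W_\lambda(z)=2\oint\sqrt{\lambda-V}\,|\dot z|_h-\lambda\int_{\mathbb D}d\theta_F+\frac4{n+2}\int_{\mathbb D}d\alpha,
$$
$$
E=\frac{|\dot z|_h}{\sqrt{\theta_F(\dot\gamma)}}-\sqrt{(\lambda-V)\,\theta_F(\dot\gamma)}.
$$
For $F=0$, a chain $\gamma\in\mathcal C$ of radius $r$ has $E=0$ when $\lambda=4/r^2$. Hence $L_F(\gamma)$ is the first-order change of $W_{4/r^2}$ on the projected circle.

**Lemma 7.** *Let $F(z,\bar z)$ be harmonic of bidegree $(2,2)$. Let $v\in\mathbb C^n$ be a unit vector and $\gamma=(e^{i\vartheta}v,0)$. Then $L_F(\gamma)=8\pi F(v)$.*

*Proof.* For $tF$ we have $\log\det h=O(t^2)$, so $V$ and $d\alpha$ are $O(t^2)$. On the line $z=\zeta v$ the metric is $(1+4tF(v)|\zeta|^2)|d\zeta|^2$. The length of the unit circle has derivative $4\pi F(v)$, and the area of the unit disc has derivative $2\pi F(v)$. Finally, $W_4=4(\text{length}-\text{area})+O(t^2)$. ∎

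For the rest of this section, $n=1$. Write $\Delta=\partial_z\partial_{\bar z}$, $h=1+\Delta F$ and $\ell=\Delta\log h$. Then
$$
W_\lambda=2\oint\sqrt{\lambda h+\tfrac23\ell}\;|dz|-\int_{\mathbb D}\big(\lambda h+\tfrac83\ell\big)\,dx\,dy. \tag{5}
$$
Suppose the mean of $\Delta F$ on $|z-c|=\rho$ is $\sum m_k\rho^{2k}$. Then the mean of $\Delta^2F$ is $\sum k^2m_k\rho^{2k-2}$. For a chain $\gamma$ over $|z-c|=r$, differentiating (5) gives
$$
\begin{aligned}
L_F(\gamma)&=\pi\sum_k\Big(4+\frac{2k^2}3-\frac4{k+1}-\frac{8k}3\Big)m_kr^{2k}\\
&=\frac{2\pi}3\sum_k\frac{k(k-1)(k-2)}{k+1}\,m_kr^{2k}.
\end{aligned} \tag{6}
$$
For $F=|z|^{10}/25$ we have $\Delta F=|z|^8$, so $m_3=16|c|^2$ and $m_4=1$. Therefore
$$
L_{|z|^{10}/25}(\gamma)=16\pi\big(|c|^2+\tfrac15\big)\qquad\text{when }r=1. \tag{7}
$$

### 4.2. The second-order term

Let $F_6=\frac18(az^4\bar z^2+\bar az^2\bar z^4)$ with $a\in\mathbb C$. By (6), $L_{F_6}$ vanishes on $\mathcal C$. Expand
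$$
\mathcal A^{tF_6}=\mathcal A_0+t\mathcal A_1+t^2\mathcal A_2+O(t^3).
$$
Fix $\gamma\in\mathcal C$, and let primes on functionals denote variations at $\gamma$. Thus $\mathcal A_0'=0$. A smooth family of loops $\gamma_t=\gamma+t\xi+O(t^2)$ is critical for $\mathcal A^{tF_6}$ up to $O(t^2)$ exactly when
$$
\mathcal A_0''(\xi,\cdot)+\mathcal A_1'=0. \tag{8}
$$
In that case the $t^2$-coefficient of $\mathcal A^{tF_6}(\gamma_t)$ is
$$
B(\gamma)=\mathcal A_2(\gamma)+\mathcal A_1'(\xi)+\tfrac12\mathcal A_0''(\xi,\xi)=\mathcal A_2(\gamma)+\tfrac12\mathcal A_1'(\xi). \tag{9}
$$
This number does not depend on the periodic solution $\xi$ of (8). Indeed, two solutions satisfy $\mathcal A_1'(\xi)=-\mathcal A_0''(\tilde\xi,\xi)=\mathcal A_1'(\tilde\xi)$.

**Lemma 8.** *Equation (8) has a periodic solution for every $\gamma\in\mathcal C$. The function $B$ is real-analytic on $\mathcal C$ and homogeneous of degree $8$. If $\gamma$ lies over $|z-c|=1$, the average of $B$ over the rotations of $\gamma$ about the $u$-axis is*
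$$
-16\pi|a|^2\big(\tfrac{23}{16}|c|^2+\tfrac7{24}\big). \tag{10}
$$

*Proof.* By (3) we may take $r=1$ and $\lambda=4$. Put $f=\Delta F_6=az^3\bar z+\bar az\bar z^3$. For $tF_6$ we have
$$
h=1+tf,\qquad \ell=t\Delta f-\tfrac12t^2\Delta(f^2)+O(t^3).
$$
The integrands in (5) are four times
$$
\begin{aligned}
\sqrt{h+\ell/6}&=1+t\nu-t^2\big(\tfrac1{24}\Delta(f^2)+\tfrac12\nu^2\big)+O(t^3),\\
h+2\ell/3&=1+t\beta-\tfrac13t^2\Delta(f^2)+O(t^3),
\end{aligned}
$$
where $\nu=f/2+\Delta f/12$ and $\beta=f+2\Delta f/3$.

Write $\langle\cdot\rangle$ for the mean on $|z-c|=1$, and $[\,\cdot\,]$ for $\frac1{2\pi}\int_{|z-c|<1}(\cdot)\,dx\,dy$. Let $\partial_\rho$ be the radial derivative about $c$, and set $q=\nu+\partial_\rho\nu-\beta$ on the circle. Consider the curves
$$
z_t=c+(1+t\psi(\vartheta))\zeta,\qquad\zeta=e^{i\vartheta}.
$$
The $t^2$-coefficient of $W_4(z_t)/8\pi$ is
$$
\tfrac13[\Delta(f^2)]-\tfrac1{24}\langle\Delta(f^2)\rangle-\tfrac12\langle\nu^2\rangle+\langle q\psi\rangle+\tfrac12\langle\dot\psi^2-\psi^2\rangle. \tag{11}
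$$
Since $W_4$ is invariant under reparametrization, $z_t$ is critical up to $O(t^2)$ when $\ddot\psi+\psi=q$.

*Solving for $\psi$.* A rotation makes $c$ real and changes only the argument of $a$. Quantities linear in $f$ can be computed for the monomial $e=z^3\bar z$, since $f=ae+\bar a\bar e$. Substituting $z=c+\zeta$ and $\bar z=c+\zeta^{-1}$ gives
$$
\begin{aligned}
2\nu_e&=z^3\bar z+\tfrac12z^2\\
&=c^3\zeta^{-1}+(c^4+\tfrac72c^2)+(3c^3+4c)\zeta+(3c^2+\tfrac32)\zeta^2+c\zeta^3,\\[2pt]
2q_e&=-z^3\bar z-\tfrac72z^2+3\zeta z^2\bar z+\zeta^{-1}z^3+\zeta z\\
&=-(c^4+\tfrac12c^2)+(3c^2+\tfrac12)\zeta^2+2c\zeta^3.
\end{aligned} \tag{12}
$$
So the Fourier coefficients $q_{\pm1}$ vanish, and we take $\psi=\sum_{|m|\ne1}q_m\zeta^m/(1-m^2)$.

*Lifting to a loop.* Define $\gamma_t=(z_t,u_t)$, with $\gamma_0=\gamma$, by
$$
\theta_{tF_6}(\dot\gamma_t)=\frac{|\dot z_t|_h}{\sqrt{4-V}}+\kappa_t,
$$
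where the constant $\kappa_t$ is chosen to make $u_t$ periodic. By Stokes' theorem, $2\pi\kappa_t$ is the $h$-area enclosed by $z_t$ minus $\oint|\dot z_t|_h/\sqrt{4-V}$. Hence
$$
\kappa_t=t\big([f]-\tfrac12\langle f-\nu-\psi\rangle\big)+O(t^2).
$$
We have $[e]=\frac12c^4+\frac34c^2$ and $\langle e\rangle=c^4+3c^2$. By (12), $\langle\nu_e+\psi_e\rangle=\frac32c^2$. Thus $\kappa_t=O(t^2)$, and so $E=O(t^2)$ along $\gamma_t$.

By (4), $\gamma_t$ is critical for $\mathcal A^{tF_6}$ up to $O(t^2)$, which solves (8). Also $\mathcal A^{tF_6}(\gamma_t)=W_4(z_t)+O(t^4)$. Therefore (11) gives
$$
\frac{B}{8\pi}=\tfrac13[\Delta(f^2)]-\tfrac1{24}\langle\Delta(f^2)\rangle-\tfrac12\langle\nu^2\rangle-\tfrac12\sum_{|m|\ne1}\frac{|q_m|^2}{m^2-1}. \tag{13}
$$
This formula holds for every complex centre $c$ and is polynomial in $c,\bar c$. The function $B$ is invariant under translations in $u$, and it is homogeneous of degree $8$ by (3). So it is real-analytic on $\mathcal C$.

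*Averaging.* Averaging over rotations of $\gamma$ is the same as averaging over $\arg a$. This replaces each quadratic expression in $f$ by $2|a|^2$ times the corresponding Hermitian expression in $e$.

Put $s=|c|^2$. We have $\Delta|e|^2=16|z|^6$, and
$$
\langle|z|^6\rangle=s^3+9s^2+9s+1,\qquad[|z|^6]=\tfrac12s^3+\tfrac94s^2+\tfrac32s+\tfrac18.
$$
Together with (12), this gives
$$
\begin{aligned}
\tfrac13[\Delta|e|^2]-\tfrac1{24}\langle\Delta|e|^2\rangle&=2s^3+6s^2+2s,\\
4\langle|\nu_e|^2\rangle&=s^4+17s^3+\tfrac{181}4s^2+26s+\tfrac94,\\
4\sum_{|m|\neq1}\frac{|(q_e)_m|^2}{m^2-1}&=-s^4-s^3+\tfrac{11}4s^2+\tfrac32s+\tfrac1{12}.
\end{aligned}
$$
The first line minus one eighth of the sum of the other two is $-\frac{23}{16}s-\frac7{24}$. Multiplying by $8\pi\cdot2|a|^2$ gives (10). ∎

## 5. Proof of Theorem 2

The principle that the action is constant on a family of closed orbits is classical. Compare Guillemin's study of Zoll metrics [G]. Weighted scaling of the chain equations is also used in [BDL].

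### Step 1. Normal form and scaling

By the formal Frobenius theorem, $M$ agrees at $p$, to any prescribed finite order, with a real-analytic hypersurface. Apply the Chern–Moser normal form [CM] and truncate. We obtain coordinates $(z,u)$ centred at $p$ in which the CR structure agrees, to as high an order as we wish, with that of $\operatorname{Im}w=|z|^2+F$. Here $F=\sum F_k$ is a polynomial, $F_k$ has weight $k$, and the following holds.

* If $n\ge2$, then $F$ begins with $F_4(z,\bar z)$, which is harmonic of bidegree $(2,2)$.
* If $n=1$, then $F$ contains only monomials $z^j\bar z^ku^l$ with $\min(j,k)\ge2$ and $\max(j,k)\ge4$. It begins with a term $F_6$ as in §4.2.

The leading term, $F_4$ or $F_6$, represents the Chern–Moser or Cartan curvature at $p$. If this curvature vanishes on an open set, that set is spherical [CM]. The hypothesis of Theorem 2 also holds at all points near $p$. So it suffices to show that the leading term is zero.

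Choose the global contact form $\theta$ to agree with $\theta_F$ to high order at $p$. Pull back the CR structure and $\varepsilon^{-2}\theta$ by $\delta_\varepsilon$. On any compact subset of $\mathbb H$, this gives a family of structures that is smooth in $\varepsilon$ and standard at $\varepsilon=0$. Up to $O(\varepsilon^9)$, with all derivatives, it is the family defined by $\sum\varepsilon^{k-2}F_k$. Let $\mathcal A_{(\varepsilon)}$ denote its action.

### Step 2. Small chains close after one turn

Suppose $\mathcal V$ contains the line spanned by $(v,0)\in H_p$. Choose a chain in $\mathcal C$ with a tangent line $y_0$ whose $z$-component is spanned by $v$. Let $\mathcal O$ be a small open ball about $y_0$ in the space of tangent lines.

The map $\delta_\varepsilon$ sends the direction $(\dot z,\dot u)$ to the direction $(\dot z,\varepsilon\dot u)$. Hence, if $\mathcal O$ and $\varepsilon_0$ are small, then $\delta_\varepsilon\mathcal O\subset\mathcal V\cap N$ for $0<\varepsilon<\varepsilon_0$. By (C1) we may also assume that $t_1<\infty$ on these sets.

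Let $U\subset N$ be the union of all orbits meeting $\bigcup_{0<\varepsilon<\varepsilon_0}\delta_\varepsilon\mathcal O$. It is open, connected and invariant. Its orbits are periodic, and $t_1<\infty$ on $U$ by (C2). Proposition 5 gives a single $k$, *independent of $\varepsilon$*, such that each of these chains closes at its $k$-th conjugate time.

Take a small transversal at $y_0$, and let $P_\varepsilon$ be the first return map of the rescaled flow. It is smooth in $\varepsilon$, and $P_0=\mathrm{id}$. For $\varepsilon=0$, the $k$-th conjugate time occurs after at most $k$ turns. By (C1), for small $\varepsilon$ and all $y$ in a fixed small ball about $y_0$, we therefore have $P_\varepsilon^jy=y$ for some $1\le j\le k$. Lemma 6 now gives $P_\varepsilon y=y$.

We obtain closed chains $\gamma_{\varepsilon,y}$ of the rescaled structures, depending smoothly on $(\varepsilon,y)$ up to $\varepsilon=0$. Parametrize them on $\mathbb R/2\pi\mathbb Z$ proportionally to time. The chains $\gamma_{0,y}$ fill an open subset of $\mathcal C$. Each $\gamma_{\varepsilon,y}$ is a critical point of $\mathcal A_{(\varepsilon)}$, so
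$$
\mathcal A_{(\varepsilon)}(\gamma_{\varepsilon,y})\ \text{ is independent of }y. \tag{14}
$$

We will apply the following observation to Taylor coefficients of (14):

$(*)$ A real-analytic function on $\mathcal C$ that is homogeneous of positive degree and constant on a nonempty open set vanishes identically.

### Step 3. The case $n\ge2$

Here $\gamma_{\varepsilon,y}=\gamma_{0,y}+O(\varepsilon^2)$, and $\gamma_{0,y}$ is critical for $\mathcal A_{(0)}$. So the $\varepsilon^2$-coefficient of (14) is $L_{F_4}(\gamma_{0,y})$. By $(*)$, $L_{F_4}=0$ on $\mathcal C$. By Lemma 7, $F_4=0$.

### Step 4. The case $n=1$

In the notation of §4.2,
$$
\mathcal A_{(\varepsilon)}=\mathcal A_0+\sum_{j=4}^8\varepsilon^jL_{F_{j+2}}+\varepsilon^8\mathcal A_2+O(\varepsilon^9),\qquad L_{F_6}=\mathcal A_1.
$$
The rescaled flow differs from the standard one by $O(\varepsilon^4)$. Thus $\gamma_{\varepsilon,y}=\gamma_{0,y}+\varepsilon^4\xi+O(\varepsilon^5)$, and criticality shows that $\xi$ solves (8). By (9), the $\varepsilon^8$-coefficient of (14) is $(L_{F_{10}}+B)(\gamma_{0,y})$. By Lemma 8 and $(*)$,
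$$
L_{F_{10}}+B=0\quad\text{on }\mathcal C. \tag{15}
$$

For real $c$, consider the chain
$$
\gamma^c(\vartheta)=(c+e^{i\vartheta},\,-2c\sin\vartheta).
$$
Average (15) over the rotations of $\gamma^c$. In the first term this amounts to averaging $F_{10}$. By the normal form conditions, that average is $b|z|^{10}/25+b'u|z|^8$ for some real $b,b'$.

The antiholomorphic map $(z,w)\mapsto(\bar z,-\bar w)$ induces $\iota(z,u)=(\bar z,-u)$. It carries the hypersurface defined by $F\circ\iota$ to the one defined by $F$. It preserves the Levi form and $R$, and changes the signs of $\theta$ and $d\alpha$. Combined with reversal of loops, it therefore preserves the action.

This operation fixes $\gamma^c$ and changes the sign of $u|z|^8$. Hence $L_{u|z|^8}(\gamma^c)=0$. By (7) and (10), the average of (15) now reads
$$
b\big(c^2+\tfrac15\big)=|a|^2\big(\tfrac{23}{16}c^2+\tfrac7{24}\big)\qquad\text{for all }c\in\mathbb R.
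$$
The coefficient of $c^2$ gives $b=\frac{23}{16}|a|^2$. The constant term then gives
$$
0=\Big(\frac7{24}-\frac{23}{80}\Big)|a|^2=\frac{|a|^2}{240}.
$$
So $F_6=0$. This proves Theorem 2. ∎

## 6. Proof of Theorem 1

All chains on $S$ are closed. On $\mathbb H$, all chains except the vertical lines are closed, and these close up modulo a vertical translation. So the listed manifolds have only closed chains.

Conversely, suppose all chains of $M$ are closed. By Theorem 2, $M$ is spherical. Its universal cover therefore has a developing map $\operatorname{dev}:\tilde M\to S$. This is a local CR diffeomorphism, equivariant under a holonomy homomorphism from $\pi_1(M)$ onto a countable group $\Gamma\subset PU(n+1,1)$.

Call a closed subset of a manifold *thin* if it lies in a countable union of submanifolds of codimension at least two. By transversality, the complement of a thin set in a connected manifold is connected and dense.

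### Step 1. Most chains lift to circles

Let $U=\{t_1<\infty\}\subset N$. This set is open, and it is invariant by (C2). Conjugate times are the times at which the developed chain completes a circuit.

If $x\notin U$, the developed chain is therefore injective. The deck transformation that shifts the lifted chain by one period then has holonomy $\eta\ne1$, and $\eta$ preserves the complex line containing the developed chain.

The lines preserved by a given $\eta\ne1$ form a proper complex subvariety of the Grassmannian of lines in $\mathbb CP^{n+1}$. The map sending a direction to the complex line of its developed chain is locally a submersion. Hence $N\setminus U$ is thin, and $U$ is connected.

Apply Proposition 5. On the open set of small chains contained in a contractible spherical chart, $t_1$ is a period function. So $k\le2n$, and $t_k=t_1$ is a period function on all of $U$. The corresponding loops depend continuously on $x\in U$, and the small ones are contractible. Thus they are all contractible. Each chain from $U$ therefore lifts to a circle in $\tilde M$ that $\operatorname{dev}$ maps bijectively onto a chain of $S$.

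### Step 2. The developing map is injective

By Baire's theorem, we can choose $\tilde p\in\tilde M$ such that $p_0=\operatorname{dev}\tilde p$ is fixed by no $\eta\in\Gamma\setminus\{1\}$. Such an $\eta$ preserves at most one chain through $p_0$, namely the one through $\eta p_0$. So only countably many transverse directions at $\tilde p$ lie over $N\setminus U$. They form a compact set, because directions close to $H$ give small chains and lie over $U$.

Let $Z\subset S$ be the union of $p_0$ and the chains of $S$ in these exceptional directions. Then $Z$ is thin, and so is $\operatorname{dev}^{-1}Z$.

For $y\in S\setminus Z$, lift the unique chain through $p_0$ and $y$ to a circle through $\tilde p$, and take the point over $y$. This defines a continuous section of $\operatorname{dev}$ over $S\setminus Z$. Its image is open and closed in the connected set $\operatorname{dev}^{-1}(S\setminus Z)$, and so equals that set.

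Thus the local diffeomorphism $\operatorname{dev}$ is one-to-one over a dense open subset of $S$. It follows that it is injective. Hence $M=\Omega/\Gamma$, where $\Omega\subset S$ is open and $\Gamma$ acts on $\Omega$ freely and properly discontinuously.

### Step 3. The set $\Lambda=S\setminus\Omega$ has at most one point

Let $y\in\Lambda$, and identify $S\setminus\{y\}$ with $\mathbb H$. The chains through $y$ that meet $\Omega$ are the vertical lines over a nonempty open subset of $\mathbb C^n$. Each component of the intersection of such a line with $\Omega$ is an open arc covering a closed chain of $M$. So each of these chains is preserved by a nontrivial element of $\Gamma$.

By Baire's theorem, a single $\eta\ne1$ preserves the vertical chains over a nonempty open subset of $\mathbb C^n$. It fixes their common point $y$, so it is a similarity of $\mathbb H$. The affine map it induces on $\mathbb C^n$ is the identity. Therefore $\eta$ is a vertical translation, and $y$ is its only fixed point in $S$.

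Since $\Gamma$ is countable, $\Lambda$ is countable. If $\Lambda$ contained a second point $y'$, then the points $\eta^my'\in\Lambda\setminus\{y\}$ would converge to $y$. This applies to every $y\in\Lambda$. So $\Lambda$ would be a nonempty countable compact set without isolated points, which is impossible.

If $\Lambda=\emptyset$, then $\Gamma$ is finite, and hence conjugate into $U(n+1)$.

If $\Lambda$ is one point, then $\Omega=\mathbb H$, and $\Gamma$ is a group of similarities containing a vertical translation. A similarity with dilation factor different from $1$ has a fixed point in $\mathbb H$. Since $\Gamma$ acts freely, $\Gamma\subset\mathbb H\rtimes U(n)$. ∎

## 7. Proof of Corollary 4

The boundary $M=\partial D$ is connected, so Theorem 1 applies. In both cases $M$ carries an infinitesimal CR automorphism $X$ transverse to $H$, induced by the Hopf field or by $\partial_u$.

By the Bochner–Hartogs theorem, $X$ extends to a holomorphic vector field on $D$, smooth up to the boundary. One of $\pm iX$ points strictly inward along $M$. Its flow $\Psi_t$ is holomorphic and maps $\bar D$ into $D$ for $t>0$.

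By the Earle–Hamilton theorem [EH], the iterates of a holomorphic self-map of a bounded domain with relatively compact image converge, locally uniformly, to its unique fixed point. So the nested sets $\Psi_t(\bar D)$ shrink to a point $o$ fixed by the flow.

It follows that $D$ is simply connected and that $D\setminus\{o\}\cong M\times(0,\infty)$. Since $\dim_{\mathbb R}D\ge4$, the manifold $M$ is simply connected. By Theorem 1, it is CR equivalent to $S$. By the Bochner–Hartogs theorem again, this equivalence and its inverse extend to mutually inverse holomorphic maps between $D$ and the ball. ∎
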